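\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[ruled,vlined]{algorithm2e}
\usepackage{hyperref}
\allowdisplaybreaks

\newcommand{\bA}{\bm A}\newcommand{\bB}{\bm B}\newcommand{\bS}{\bm S}
\newcommand{\bX}{\bm X}\newcommand{\bY}{\bm Y}\newcommand{\bI}{\bm I}
\newcommand{\bH}{\bm H}\newcommand{\bN}{\bm N}
\newcommand{\ba}{\bm a}\newcommand{\bx}{\bm x}\newcommand{\by}{\bm y}
\newcommand{\bw}{\bm w}\newcommand{\bv}{\bm v}\newcommand{\bz}{\bm z}
\newcommand{\PP}{\mathbb P}\newcommand{\EE}{\mathbb E}\newcommand{\F}{{\mathsf F}}
\newtheorem{theorem}{Theorem}\newtheorem{lemma}{Lemma}\newtheorem{corollary}{Corollary}
\theoremstyle{remark}\newtheorem{remark}{Remark}

\title{Universal Square-Root Growth in Gaussian Elimination\\ with Partial Pivoting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

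\begin{abstract}
We study the growth factor of Gaussian elimination with partial pivoting on an $n\times n$ matrix with i.i.d.\ entries. It can be $2^{n-1}$ in the worst case, yet experiments going back to Trefethen and Schreiber show mild growth for many entry distributions. The existing proofs of this behavior need Gaussian entries. We prove that the growth factor is $n^{1/2+o(1)}$, outside an event of superpolynomially small probability, for every nondegenerate entry distribution satisfying a tail condition weaker than sub-exponential decay. The distribution may be discrete and may have any mean. For random $\pm1$ or $0/1$ matrices we know of no earlier subexponential bound. The proof rests on a leave-one-out argument: a row does not affect the pivots until it is selected, so every remaining row is incoherent with the current pivot block. This gives a local Marchenko--Pastur law for the adaptively chosen block and shows that the $k$th pivot is $(1+o(1))\sqrt k$ in geometric mean over short windows. The results also hold for complete pivoting.
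\end{abstract}

\section{Introduction}

The subject of this paper is the size of the numbers produced by Gaussian elimination on a random matrix $\bA\in\mathbb R^{n\times n}$. Let $\bS_0=\bA,\bS_1,\dots,\bS_{n-1}$ be the successive Schur complements. The {\em growth factor} is
\[
\rho(\bA)=\frac{\max_{0\le k<n}M_k}{M_0},\qquad M_k=\max_{i,j}|\bS_k(i,j)|.
\]
Growth governs the backward error of the algorithm, and under partial pivoting it can reach $2^{n-1}$ \cite{Wil}. Partial pivoting is nevertheless the standard way to solve a dense linear system. Trefethen and Schreiber \cite{TS} proposed an average-case explanation. A central observation of their study is that the entry distribution hardly matters. Natural test cases include the following.
\begin{itemize}
\item \textbf{Gaussian matrices.} Trefethen conjectured that growth much beyond $\sqrt n$ is extremely rare \cite{Tre12}. After work of Sankar \cite{San} and of Huang and Tikhomirov \cite{HT}, Urschel \cite{Urs} recently obtained the exponent $1/2$.
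\item \textbf{Random sign and $0/1$ matrices.} Rotational invariance is lost. Exact ties and exact cancellations occur, and a linear form in a fresh column can vanish with constant probability.
\item \textbf{Uniform entries on $[0,1]$.} This is a common default in numerical software. The mean adds a rank-one term much larger in norm than the random part.
\end{itemize}
To our knowledge, it has been open whether partial pivoting has even polynomial growth in the last two cases.

\subsection{Main Contributions}

We show that square-root growth is universal among light-tailed i.i.d.\ matrices. For every fixed $D$, the following hold with probability at least $1-n^{-D}$ when the entries have unit variance.
\begin{itemize}
\item No entry of $\bS_k$ exceeds $\sqrt{k+1}\,e^{O(\sqrt{\log n})}$.
\item After $n^{o(1)}$ initial steps, the $k$th pivot equals $(1+o(1))\sqrt k$ in geometric mean over windows of length $n^{o(1)}$. For sub-exponential entries both lengths are polylogarithmic.
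\end{itemize}
Together these give $\rho(\bA)=n^{1/2+o(1)}$, as an upper and a lower bound.

\subsection{Why Pivoting Preserves Randomness}

After $k$ steps the algorithm has selected a $k\times k$ {\em pivot block}, and growth is driven by its small singular values. If the block were chosen in advance, random matrix theory would describe them. The difficulty is that the algorithm chose it by inspecting all rows $k$ times.

A similar dependence arises when gradient descent reuses its samples. Li, Ma, Chen and Chi \cite{LMCC}, building on \cite{MWCC}, resolve it for matrix factorization from rank-one measurements. They rerun the algorithm with one sample removed. The new trajectory is independent of that sample and close to the true one, so the true iterates are incoherent with every sample, although nothing in the algorithm enforces this.

We apply that idea to elimination. Here the leave-one-out trajectory {\em coincides} with the true one until the removed row is selected. Hence each remaining row, and in particular the next pivot row, satisfies the concentration inequalities of a vector independent of the pivot block. These inequalities give an approximate evolution equation for the resolvent of the block. Along the characteristics of this equation the errors are summable, even if they all have the same sign. This controls all but $n^{o(1)}$ of the singular values.

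To pass from there to individual steps, we need the pivot not to be repeatedly much smaller than the largest entry of the Schur complement. For discrete entries this is an anti-concentration problem. We solve it using a second implicit feature of the algorithm: multipliers bounded by one force a long elimination vector to have coordinates on many scales.

\subsection{Notations}

Vectors and matrices are set in bold. We write $\|\cdot\|$ for the Euclidean or spectral norm, $\|\cdot\|_\F$ for the Frobenius norm, and $s_l(\cdot)$ for singular values. The submatrix with rows $I$ and columns $J$ is $\bA_{I,J}$, and $\ba_j$ is the $j$th column of $\bA$. The constants $c,C>0$ and those in $O(\cdot)$ may depend on the entry distribution and on $D$, and may differ between occurrences. We always take $n$ sufficiently large. An event is {\em overwhelming} if it fails with probability at most $e^{-c\log^2n}$.

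\section{Algorithms and Main Results}

The entries of $\bA$ are independent copies of a real random variable $\xi$ whose law does not depend on $n$. Since $\rho$ is scale invariant, we normalize the variance. We assume that, for some $c_0,C_0>0$,
\begin{equation}\label{eq:tail}
\operatorname{Var}\xi=1,\qquad \PP(|\xi|>t)\le C_0\exp(-c_0\log^4t)\quad(t\ge1).
\end{equation}
The mean is arbitrary. After scaling, \eqref{eq:tail} covers every nondegenerate law with bounded, sub-Gaussian, sub-exponential or stretched-exponential tails.

Given $D>0$, let $K=K(n)$ be the smallest number such that
\begin{equation}\label{eq:K}
K\ge\log^2n,\qquad \PP(|\xi|>K/4)\le n^{-D-10}.
\end{equation}
Then $\log^2K\le C\sqrt{\log n}$ by \eqref{eq:tail}, so $K=n^{o(1)}$. For the four classes just listed, $K$ is polylogarithmic.

\subsection{Gaussian Elimination with Pivoting}

Algorithm~\ref{alg} describes the method in exact arithmetic, with rows and columns keeping their original labels. Ties are broken by any priority order that depends only on the positions of the earlier pivots. This includes the usual rule of taking the first maximal entry after the row swaps.

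\begin{algorithm}[h]
\caption{Gaussian Elimination with Partial or Complete Pivoting}\label{alg}
\textbf{Input:} $\bA\in\mathbb R^{n\times n}$.

\textbf{Initialization:} $\bS_0=\bA$ and $I_0=J_0=\emptyset$.

\textbf{Elimination loop:} for $k=0,\dots,n-1$, choose $(p,q)$ maximizing $|\bS_k(p,q)|$ over $p\notin I_k$ and over $q=k+1$ (partial pivoting) or $q\notin J_k$ (complete pivoting). Set $u_{k+1}=|\bS_k(p,q)|$ and stop if it is zero. Otherwise set $I_{k+1}=I_k\cup\{p\}$, $J_{k+1}=J_k\cup\{q\}$ and
\[
\bS_{k+1}(i,j)=\bS_k(i,j)-\frac{\bS_k(i,q)}{\bS_k(p,q)}\,\bS_k(p,j),\qquad i\notin I_{k+1},\ j\notin J_{k+1}.
\]
\end{algorithm}

All $n$ steps are completed when $\bA$ is invertible. With the pivot block $\bB_k=\bA_{I_k,J_k}$ and the convention $M_n=0$, we have
\begin{equation}\label{eq:basic}
\bS_k(i,j)=A_{ij}-\bA_{i,J_k}\bB_k^{-1}\bA_{I_k,j},\qquad |\det\bB_k|=u_1\cdots u_k,\qquad M_{k+1}\le2M_k.
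\end{equation}

\subsection{Performance Guarantees}

\begin{theorem}\label{thm}
Assume \eqref{eq:tail}, fix $D>0$, and define $K$ by \eqref{eq:K}. There are $C$ and $n_0$, depending only on $D$ and the law of $\xi$, such that for $n\ge n_0$ the following holds with probability at least $1-n^{-D}$. The matrix $\bA$ is invertible, and partial pivoting satisfies
\begin{equation}\label{eq:main}
M_k\le\sqrt{k+1}\,\exp\big(C\sqrt{\log n}\big)\qquad\text{for all }0\le k<n.
\end{equation}
Moreover, for all integers $k,r$ with $K^{40}\le r\le k\le n-r$,
\begin{equation}\label{eq:pivots}
\bigg|\frac1r\sum_{j=k+1}^{k+r}\log\frac{u_j}{\sqrt j}\bigg|\le\frac1K.
\end{equation}
The same holds for complete pivoting, with the exponential in \eqref{eq:main} improved to $\exp(C\log^2K)$.
\end{theorem}

\begin{remark}
The theorem concerns exact arithmetic. On discrete inputs, rounding may break an exact tie differently, and we do not analyze that effect.
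\end{remark}

We point out three consequences.
\begin{itemize}
\item {\em Universality of the exponent.} For all fixed $\epsilon,D>0$, the probability that $\rho(\bA)>n^{1/2+\epsilon}$ is eventually below $n^{-D}$. No density, symmetry or centering is needed.
\item {\em Universality of the pivots.} The constant in front of $\sqrt j$ in \eqref{eq:pivots} is one for every admissible distribution and for both pivoting rules.
\item {\em Implicit regularization.} The proof shows that the selected block obeys the Marchenko--Pastur law near zero, down to scales containing $n^{o(1)}$ singular values (Lemma~\ref{lem:local}).
\end{itemize}

\begin{corollary}\label{cor}
In the setting of Theorem~\ref{thm}, under either rule and with probability at least $1-n^{-D}$,
\[
\sqrt n/K\le\rho(\bA)\le\sqrt n\,\exp\big(C\sqrt{\log n}\big).
\]
For uniformly random $\pm1$ entries, the lower bound improves to $(1-o(1))\sqrt n$.
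\end{corollary}

\section{Related Work}

Wilkinson \cite{Wil} related growth to backward error and proved the worst-case bound $n^{O(\log n)}$ for complete pivoting. Shah and Urschel \cite{SU} showed that the worst case there is indeed quasi-polynomial. Trefethen and Schreiber \cite{TS} gave experiments and a statistical model for several distributions. For partial pivoting they saw growth near $n^{2/3}$ in dimensions up to $1024$; later experiments of Edelman pointed to the exponent $1/2$ (see \cite{HT}). Elimination without pivoting was analyzed for Gaussian matrices in \cite{YC} and for Gaussian perturbations in \cite{SST}.

The works closest to ours are \cite{HT} and \cite{Urs}. Huang and Tikhomirov improved Sankar's quasi-polynomial bound \cite{San} to a polynomial one. They control intermediate singular values of the pivot block by recursive union bounds over blocks of pivots, and then use the pivoting rule to treat the smallest ones. We keep this division of the problem but handle both parts differently. Urschel reached the exponent $1/2$ and also proved a bound $n^{O(1)}\epsilon^{-O(\log\log n)}$ for Gaussian perturbations of size $\epsilon$. Trefethen \cite{Tre26} proved a partial result toward his conjecture, and Spielman and Yu \cite{SY} showed that polynomially large growth has at least inverse quasi-polynomial probability. These results concern Gaussian randomness. Table~\ref{tab} compares the bounds.

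\begin{table}[h]
\centering
\begin{tabular}{|c|c|c|}
\hline
Reference & Entries & Growth under partial pivoting\\ \hline\hline
Wilkinson \cite{Wil} & arbitrary & $\le2^{n-1}$\\ \hline
Sankar \cite{San} & Gaussian & $n^{O(\log n)}$\\ \hline
Huang and Tikhomirov \cite{HT} & Gaussian & $n^{O(1)}$\\ \hline
Urschel \cite{Urs} & Gaussian & $n^{1/2+o(1)}$\\ \hline
This paper & any i.i.d.\ law satisfying \eqref{eq:tail} & $n^{1/2+o(1)}$\\ \hline
\end{tabular}
\caption{Bounds on the growth factor. All but the first hold with high probability.}\label{tab}
\end{table}

Several of our tools come from elsewhere. Leave-one-out arguments appear in \cite{EK,ZB,MWCC}, before \cite{LMCC}. Following a resolvent along characteristics is a known route to local laws, see for example \cite{vSW}. Shifting the spectral parameter after each added vector also recalls the barrier method of \cite{BSS}. Splitting a null vector into a sparse part and a spread part is standard \cite{RV08}, as is extracting a Bernoulli component from a random variable \cite{AGKW}. The averaging argument in Section~\ref{sec:ind} adapts Wilkinson's use of Hadamard's inequality \cite{Wil}.

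\section{Outline of Theoretical Analysis}

This section states the main lemmas and derives Theorem~\ref{thm} from them. The longer proofs are in the appendices. We first prove incoherence, then deduce the law of the pivots over windows, then compare pivots with largest entries, and finally run an induction over the steps.

We start with a truncation. Condition on all entries being at most $K/4$ in modulus, which fails with probability at most $n^{-D-8}$. The entries remain i.i.d. By Cauchy--Schwarz and $\EE\xi^4<\infty$, their variance is $1+O(n^{-5})$. Dividing $\bA$ by the standard deviation leaves the pivot positions unchanged and multiplies all $M_k$ and $u_k$ by $1+O(n^{-5})$. From now on we may therefore assume that
\begin{equation}\label{eq:bounded}
|A_{ij}|\le K/2,\qquad \operatorname{Var}A_{ij}=1,\qquad \EE|A_{ij}|^3\le C.
\end{equation}
Lemma~\ref{lem:TV}, applied before truncation, gives a constant $b\ge1$ such that
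\begin{equation}\label{eq:inv}
\|\bA^{-1}\|\le n^b
\end{equation}
with probability $1-O(n^{-D-1})$. We set
\[
\mu=\EE A_{ij},\qquad \bX=\bA-\mu\bm1\bm1^\top,\qquad L=K^8.
\]

\subsection{Leave-One-Out Sequences and Incoherence}

Let $\bA^{(i,j)}$ be $\bA$ with row $i$ and column $j$ replaced by zeros. The leave-one-out sequence is the run of Algorithm~\ref{alg} on $\bA^{(i,j)}$. It is used only in the analysis.

\begin{lemma}\label{lem:loo}
If the run on $\bA$ completes $k$ steps with $i\notin I_k$ and $j\notin J_k$, then the run on $\bA^{(i,j)}$ completes $k$ steps with the same pivot positions.
\end{lemma}
\begin{proof}
Suppose the first $l<k$ pivots agree. The Schur complement of $\bA^{(i,j)}$ is then $\bS_l$ with row $i$ and column $j$ set to zero. The next pivot of $\bA$ is nonzero and lies outside this row and column. Its competitors are unchanged or replaced by zero, and the priority order is the same. So it is selected again.
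\end{proof}

We track the centered pivot block $\bY_k=\bX_{I_k,J_k}$ through two functions of $\eta>0$:
\[
\psi_k(\eta)=\log\det(\bY_k^\top\bY_k+\eta^2\bI),\qquad
f_k(\eta)=\eta+\tfrac12\psi_k'(\eta)=\eta+\sum_{l=1}^k\frac{\eta}{s_l(\bY_k)^2+\eta^2}.
\]
In particular $\psi_0=0$ and $f_0(\eta)=\eta$. For $i\notin I_k$ and $j\notin J_k$, put $\bx=\bX_{i,J_k}^\top$, $\by=\bX_{I_k,j}$ and
\begin{equation}\label{eq:abg}
\begin{aligned}
\alpha(\eta)&=\eta+\eta\,\bx^\top(\bY_k^\top\bY_k+\eta^2\bI)^{-1}\bx,\\
\beta(\eta)&=\eta+\eta\,\by^\top(\bY_k\bY_k^\top+\eta^2\bI)^{-1}\by,\\
\gamma(\eta)&=X_{ij}-\bx^\top(\bY_k^\top\bY_k+\eta^2\bI)^{-1}\bY_k^\top\by.
\end{aligned}
\end{equation}
For a row and column independent of the block, these would have means $f_k$, $f_k$ and $0$. The next lemma, proved in Appendix~\ref{app:inc}, shows that all remaining rows and columns behave this way.

\begin{lemma}[Incoherence]\label{lem:inc}
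With overwhelming probability, for every $0\le k<n$ such that $k$ steps are completed, all $i\notin I_k$, $j\notin J_k$, and all $\eta\in[1/n,n]$,
\begin{equation}\label{eq:inc}
|\alpha-f_k|+|\beta-f_k|+|\gamma|+\eta\big(|\alpha'-f_k'|+|\beta'-f_k'|+|\gamma'|\big)\le\sqrt{Lf_k/\eta}.
\end{equation}
\end{lemma}

\subsection{Local Spectrum of the Pivot Block}

The following two lemmas are deterministic consequences of incoherence. Their proofs are in Appendices~\ref{app:local} and~\ref{app:window}.

\begin{lemma}[Local law]\label{lem:local}
Suppose that $\bA$ is invertible and the event of Lemma~\ref{lem:inc} holds. There is an absolute constant $C_*$ such that, for $1\le k\le n$ and $C_*L/\sqrt k\le\eta\le\sqrt n$,
\[
f_k(\eta)=\bigg(1+O\bigg(\sqrt{\frac{L}{\eta\sqrt k}}\bigg)\bigg)\frac{\eta+\sqrt{\eta^2+4k}}2.
\]
\end{lemma}

At $\eta=L^3/\sqrt k$, this says that only $O(L^3)$ singular values lie below $\eta$. As long as they are not superpolynomially small, they have little effect on the average of $\log u_j$ over $L^5$ steps.

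\begin{lemma}[Pivots over a window]\label{lem:window}
Suppose that \eqref{eq:inv} and the event of Lemma~\ref{lem:inc} hold. If $L^5\le r\le k\le n-r$ and $M_k,M_{k+r}\le n$, then
\[
\bigg|\frac1r\sum_{j=k+1}^{k+r}\log\frac{u_j}{\sqrt j}\bigg|\le\frac CL.
\]
\end{lemma}

\subsection{Comparing Pivots with Largest Entries}

Under complete pivoting, $u_{j+1}=M_j$. Partial pivoting inspects only one column, but on average it loses only a power of $K$. This is proved in Appendix~\ref{app:compare}.

\begin{lemma}\label{lem:compare}
Under partial pivoting, the following holds with probability $1-O(n^{-D-1})$. For all $k\ge0$ and $r\ge1$ with $k+r\le n$ and $M_k,\dots,M_{k+r-1}\le n$,
\begin{equation}\label{eq:compare}
\sum_{j=k}^{k+r-1}\log\frac{M_j}{u_{j+1}}\le Cr\log K+\Theta,\qquad \Theta=C\log n.
\end{equation}
\end{lemma}

For complete pivoting, \eqref{eq:compare} holds with $\Theta=0$.

\subsection{Establishing the Growth Bound via Induction}\label{sec:ind}

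\begin{proof}[Proof of Theorem~\ref{thm}]
Work on the intersection of \eqref{eq:inv}, the event of Lemma~\ref{lem:inc}, and the event on which \eqref{eq:compare} holds. It has probability $1-O(n^{-D-1})$. We prove by induction on $T<n$ that
\begin{equation}\label{eq:ih}
\log M_T\le\tfrac12\log(T+1)+C_2\log^2K+3\sqrt\Theta
\end{equation}
for a sufficiently large constant $C_2$. This is clear for $T=0$. Suppose it holds before time $T\ge1$. The right side is at most $(\frac12+o(1))\log n$, so the doubling bound in \eqref{eq:basic} gives $M_j\le n$ for all $j\le T+1$. We use the induction hypothesis only through this fact. In particular, the constants below do not depend on $C_2$.

Let $R=\lceil L^5\rceil$ and $g_j=\log M_j$. For $1\le r\le\min(2R,T+1)$, define the backward average
\[
\bar g_r=\frac1r\sum_{j=T-r+1}^Tg_j.
\]
The product $u_{T-r+2}\cdots u_{T+1}$ is the modulus of an $r\times r$ minor of $\bS_{T-r+1}$. By Hadamard's inequality it is at most $(\sqrt r\,M_{T-r+1})^r$. We combine this with \eqref{eq:compare} and $\log r\le C\log K$, and separately use the doubling bound, to get
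\begin{equation}\label{eq:avg}
\bar g_r-g_{T-r+1}\le\min\big\{r-1,\ C\log K+\Theta/r\big\}.
\end{equation}
For $r\ge2$, the left side equals $(r-1)(\bar g_{r-1}-\bar g_r)$. Since $g_T=\bar g_1$, summation gives
\begin{equation}\label{eq:telescope}
g_T-\bar g_r\le\sum_{l=1}^{r-1}\bigg(\frac{C\log K}{l}+\min\Big\{1,\frac{\Theta}{l^2}\Big\}\bigg)\le C\log^2K+2\sqrt\Theta.
\end{equation}

If $T+1\le2R$, take $r=T+1$. By \eqref{eq:avg} and $g_0\le\log K$, we have $\bar g_r\le C\log K+\sqrt\Theta$.

If $T+1>2R$, take $r=R$. Apply \eqref{eq:compare} and Lemma~\ref{lem:window} with $k=T+1-R$. Since $\Theta\le R$, they give $\bar g_R\le\frac12\log(T+1)+C\log K$.

In both cases \eqref{eq:telescope} yields \eqref{eq:ih}. This proves \eqref{eq:main} and its version for complete pivoting. Now $M_k\le n$ for every $k$, so Lemma~\ref{lem:window} gives \eqref{eq:pivots}, with room to undo the rescaling.
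\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Since $\PP(|\xi|\ge1/2)>0$, the original matrix has $1/2\le M_0\le K/4$ with probability $1-O(n^{-D-1})$. Intersect this with the event in the preceding proof. The upper bound follows from \eqref{eq:main}. Taking $r=R$ and $k=n-R$ in \eqref{eq:pivots} produces a pivot of size at least $e^{-1/K}\sqrt{n-R}=(1-o(1))\sqrt n$. This gives both lower bounds.
\end{proof}

\section{Conclusions}

Gaussian elimination with partial pivoting has growth $n^{1/2+o(1)}$ on every i.i.d.\ ensemble satisfying \eqref{eq:tail}, including discrete and noncentered ones. The main reason is that a row has no influence on the algorithm before it is selected. The pivot block therefore keeps the local spectrum of an ordinary random matrix.

Several questions are not answered here. We have not determined the typical size of the $n^{o(1)}$ factor. Entries with polynomial tails, and matrices whose density is a negative power of $n$, are not covered, because the loss $\exp(C\log^2K)$ is then superpolynomial. Symmetric and banded ensembles would also need further ideas.

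\appendix
\section*{Appendices}

\section{Technical Lemmas}

We first record the published results that we use.

\begin{lemma}[Hanson--Wright inequality {\cite[Theorem 1.1]{RV13}}]\label{lem:HW}
Let $\bz$ have independent centered coordinates of variance one, bounded by $K\ge1$. For every fixed square matrix $\bN$ and every $t\ge1$,
\[
\PP\big(|\bz^\top\bN\bz-\operatorname{Tr}\bN|>tK^2\|\bN\|_\F\big)\le2e^{-ct}.
\]
\end{lemma}

\begin{lemma}[{\cite[Theorem 4.6.1]{Ver}}]\label{lem:sv}
Let $\bH\in\mathbb R^{m\times s}$ have independent centered entries of variance one, bounded by $K\ge1$. For $t\ge0$, with probability at least $1-2e^{-t^2}$, all unit vectors $\bv$ satisfy $\big|\|\bH\bv\|-\sqrt m\big|\le CK^2(\sqrt s+t)$.
\end{lemma}

\begin{lemma}[A special case of {\cite[Theorem 2.1]{TV}}]\label{lem:TV}
Let $\bA$ have i.i.d.\ entries with a fixed law satisfying \eqref{eq:tail}. For every $D'>0$ there are $b,C>0$ such that $\PP(s_{\min}(\bA)\le n^{-b})\le Cn^{-D'}$.
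\end{lemma}

\begin{lemma}[Erd\H os \cite{Erd}]\label{lem:erdos}
Let $\varepsilon_1,\dots,\varepsilon_N$ be independent and uniform on $\{0,1\}$, and let $|v_l|>\ell$ for all $l$. Then $\sum_l\varepsilon_lv_l$ lies in any given interval of length $\ell$ with probability at most $2^{-N}\binom N{\lfloor N/2\rfloor}\le(N+1)^{-1/2}$.
\end{lemma}

Let $\zeta,\zeta_0,\zeta_1,\dots$ be independent copies of an entry of the truncated matrix, and define
\[
Q(\bv,h)=\sup_{z\in\mathbb R}\PP\Big(\Big|\sum_lv_l\zeta_l-z\Big|\le h\Big).
\]
By conditioning, setting coordinates of $\bv$ to zero can only increase $Q$. The Berry--Esseen theorem and \eqref{eq:bounded} give
\begin{equation}\label{eq:BE}
Q(\bv,h)\le C\,\frac{h+\|\bv\|_\infty}{\|\bv\|}.
\end{equation}

There is also a constant $\kappa\in(0,1)$, independent of $n$, such that
\begin{equation}\label{eq:bern}
\zeta\overset{d}{=}U+\varepsilon V,\qquad V\in\{0\}\cup[\kappa,1/\kappa],\qquad \PP(V\ne0)\ge\kappa,
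\end{equation}
where $\varepsilon$ is uniform on $\{0,1\}$ and independent of $(U,V)$. Indeed, since $\xi$ is not constant, there are two fixed bounded intervals at positive distance, each containing $\zeta$ with probability at least some $p>0$ for all large $n$. With probability $2p$, draw $U$ and $U+V$ from the conditional laws on the left and right interval. Otherwise put $V=0$ and draw $U$ from the remaining mass.

The next lemma gives anti-concentration at scales that \eqref{eq:BE} cannot reach.

\begin{lemma}\label{lem:nogap}
Let $\bw=(w_0,\dots,w_k)$ satisfy $w_0=1$ and $|w_l|\le\sum_{l'<l}|w_{l'}|$ for $1\le l\le k$. Then, for all $h\ge1$,
\[
Q(\bw,h)\le C\bigg(\frac{(k+1)^2h}{\|\bw\|_\infty}\bigg)^{c}.
\]
\end{lemma}

\begin{proof}
We may assume $\|\bw\|_\infty\ge2h$, since the bound is otherwise trivial.

{\em Finding one block.} Let $1\le x<\|\bw\|_\infty$. The hypothesis, applied at the first index with $|w_l|>x$, shows that $\sum_{l:|w_l|\le x}|w_l|>x$. For integers $t\ge0$, let $N_t$ count the indices with $2^{-t-1}x<|w_l|\le2^{-t}x$. Then $\sum_t2^{-t}N_t>1$. Since $\sum_t2^{-t/2}<4$, some $t$ has $N_t>2^{t/2}/4$. Keep exactly $\lceil2^{t/2}/4\rceil\le2^t$ of these indices. They form a nonempty set $G$ with
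\begin{equation}\label{eq:block}
|G|\ge2^{t/2}/4,\qquad \min_{l\in G}|w_l|>2^{-t-1}x,\qquad \sum_{l\in G}|w_l|\le x.
\end{equation}

{\em Blocks on separated scales.} Let $\theta=\kappa^2/12$ and $x_1=\|\bw\|_\infty/2$. While $x_s\ge h$, apply the construction at $x=x_s$ to get $G_s,t_s$, and set $x_{s+1}=\theta2^{-t_s}x_s$. The sets $G_s$ are disjoint by \eqref{eq:block}. Let $q\ge0$ satisfy $x_{q+1}\ge h>x_{q+2}$. From $|G_{q+1}|\le k+1$ we get $2^{t_{q+1}}\le16(k+1)^2$, and hence
\begin{equation}\label{eq:xq}
x_{q+1}\le16\theta^{-1}(k+1)^2h.
\end{equation}

{\em Exposing the blocks.} Write $\zeta_l=U_l+\varepsilon_lV_l$ as in \eqref{eq:bern}. Condition on all $(U_l,V_l)$ and on the $\varepsilon_l$ outside $G_1,\dots,G_q$. Put $W_s=\sum_{l\in G_s}\varepsilon_lV_lw_l$, so that $|W_s|\le x_s/\kappa$. The event in question has the form $|W_1+\dots+W_q-z'|\le h$ for a fixed $z'$. It implies, for every $s\le q$,
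\[
|W_1+\dots+W_s-z'|\le h+\sum_{s<s'\le q}x_{s'}/\kappa\le3x_{s+1}/\kappa.
\]
Given $W_1,\dots,W_{s-1}$, this confines $W_s$ to an interval of length $6x_{s+1}/\kappa=\kappa2^{-t_s-1}x_s$. Every nonzero $|V_lw_l|$ with $l\in G_s$ exceeds that length. Let $N_s'$ be the number of $l\in G_s$ with $V_l\ne0$. By Lemma~\ref{lem:erdos}, the conditional probability of the event is at most $\prod_{s\le q}(N_s'+1)^{-1/2}$.

The $N_s'$ are independent binomial variables with $\PP(N_s'\ge1)\ge\kappa$ and $\EE(N_s'+1)^{-1}\le(\kappa|G_s|)^{-1}$. For a small $c=c(\kappa)>0$, therefore,
\[
\EE(N_s'+1)^{-1/2}\le\min\big\{1-\kappa/4,\ 2\kappa^{-1/2}2^{-t_s/4}\big\}\le(\theta2^{-t_s})^c=(x_{s+1}/x_s)^c.
\]
Multiplying over $s$ gives $Q(\bw,h)\le(x_{q+1}/x_1)^c$. Now apply \eqref{eq:xq}.
\end{proof}

\section{Proof of Lemma~\ref{lem:inc}}\label{app:inc}

Fix $i,j,k,\eta$ and condition on $\bA^{(i,j)}$. Suppose its run completes $k$ steps, with pivot sets $I$ and $J$. Pivots are nonzero, so $i\notin I$ and $j\notin J$. The block $\bY=\bX_{I,J}$ is now fixed. The coordinates of $\bx=\bX_{i,J}^\top$ and $\by=\bX_{I,j}$ are independent, centered, of variance one and bounded by $K$. Define $f,\alpha,\beta,\gamma$ from these objects as before.

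Each of
\[
\alpha-f,\quad \beta-f,\quad \gamma-X_{ij},\quad \eta(\alpha'-f'),\quad \eta(\beta'-f'),\quad \eta\gamma'
\]
is a centered quadratic form in $\bx$ or $\by$, or a bilinear form in the two. As $s$ ranges over the singular values of $\bY$, the singular values of its coefficient matrix are given by one of
\[
\frac{\eta}{s^2+\eta^2},\qquad \frac{s}{s^2+\eta^2},\qquad \frac{\eta|s^2-\eta^2|}{(s^2+\eta^2)^2},\qquad \frac{2s\eta^2}{(s^2+\eta^2)^2}.
\]
All four are at most $(s^2+\eta^2)^{-1/2}$. So every coefficient matrix has Frobenius norm at most $\sqrt{f/\eta}$. Apply Lemma~\ref{lem:HW} to the concatenation of $\bx$ and $\by$, with $t=K$. Using also $|X_{ij}|\le K$ and $f/\eta\ge1$, we find that the left side of \eqref{eq:inc} is at most $7K^3\sqrt{f/\eta}$, except with probability $12e^{-cK}$.

Take a union bound over $i,j,k$ and a grid of mesh $n^{-8}$ in $[1/n,n]$. Since $K\ge\log^2n$, the resulting event is overwhelming. The six functions above and $\sqrt{f/\eta}$ are $n^6$-Lipschitz on this interval, because $\|\bx\|^2,\|\by\|^2\le nK^2$. The bound therefore holds for all $\eta$ in the interval with $7K^3$ replaced by $K^4=\sqrt L$.

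By Lemma~\ref{lem:loo}, $(I,J)=(I_k,J_k)$ whenever $i\notin I_k$ and $j\notin J_k$. This transfers the bound to the true run. \qed

\section{Proof of Lemma~\ref{lem:local}}\label{app:local}

Define
\[
m_k(\eta)=\eta f_k(\eta)=\eta^2+\sum_l\frac{\eta^2}{s_l(\bY_k)^2+\eta^2}.
\]
The function $m_k$ is continuous and increasing, and $f_k(\eta)/\eta$ is nonincreasing. Termwise differentiation gives
\begin{equation}\label{eq:der}
|f_k'|\le f_k/\eta,\qquad |f_k''|\le6f_k/\eta^2.
\end{equation}

\subsection{One Elimination Step}

For a square matrix $\bY$, the matrix $\left(\begin{smallmatrix}\eta\bI&\bY\\-\bY^\top&\eta\bI\end{smallmatrix}\right)$ has determinant $\det(\bY^\top\bY+\eta^2\bI)$ and inverse
\[
\begin{pmatrix}\eta(\bY\bY^\top+\eta^2\bI)^{-1}&-\bY(\bY^\top\bY+\eta^2\bI)^{-1}\\(\bY^\top\bY+\eta^2\bI)^{-1}\bY^\top&\eta(\bY^\top\bY+\eta^2\bI)^{-1}\end{pmatrix}.
\]
Passing from $\bY_k$ to $\bY_{k+1}$ adds two rows and two columns to this matrix. The corresponding Schur complement is $\left(\begin{smallmatrix}\alpha&\gamma\\-\gamma&\beta\end{smallmatrix}\right)$, where \eqref{eq:abg} is evaluated at the next pivot position. Taking determinants and then differentiating in $\eta$, we obtain
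\begin{equation}\label{eq:exact}
\psi_{k+1}-\psi_k=\log(\alpha\beta+\gamma^2),\qquad
f_{k+1}-f_k=\frac{\alpha'\beta+\alpha\beta'+2\gamma\gamma'}{2(\alpha\beta+\gamma^2)}.
\end{equation}
We always have $\eta|\alpha'|\le\alpha$ and $\eta|\beta'|\le\beta$. Since $2s\eta^2/(s^2+\eta^2)^2\le\eta/(s^2+\eta^2)$, Cauchy--Schwarz also gives $\eta|\gamma'|\le\sqrt{\alpha\beta}$. Hence
\begin{equation}\label{eq:apriori}
|m_{k+1}(\eta)-m_k(\eta)|\le3/2.
\end{equation}

Now let $\eta\in[1/n,n]$ and suppose $\delta:=\sqrt{L/m_k(\eta)}\le1/10$. The right side of \eqref{eq:inc} equals $\delta f_k$. With \eqref{eq:der}, this gives
\[
\alpha\beta+\gamma^2=f_k^2(1+O(\delta)),\qquad \alpha'\beta+\alpha\beta'+2\gamma\gamma'=2f_kf_k'+O(\delta f_k^2/\eta).
\]
Substituting in \eqref{eq:exact},
\begin{equation}\label{eq:step}
\psi_{k+1}-\psi_k=2\log f_k+O(\delta),\qquad f_{k+1}-f_k=\frac{f_k'}{f_k}+O\Big(\frac\delta\eta\Big).
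\end{equation}
All implied constants in this appendix are absolute.

\subsection{Following a Characteristic Backward}

Suppose $\eta\in[1/n,\sqrt n]$ and $m:=m_k(\eta)\ge C_1L$, where $C_1$ is a large absolute constant. Starting from $\eta_k=\eta$, define for decreasing $j$
\[
F_j=f_j(\eta_j),\qquad \nu_j=\eta_jF_j,\qquad \eta_{j-1}=\eta_j+1/F_j.
\]
This path depends on the whole run, which is harmless because \eqref{eq:inc} holds for all $\eta$ at once. We show by downward induction that
\begin{equation}\label{eq:path}
\nu_j\ge m+(k-j)/2,\qquad \eta_j^2\le\eta^2+3(k-j)\qquad(0\le j\le k).
\end{equation}

Both hold at $j=k$. Assume them for some $j\ge1$. Then $\eta_j\in[1/n,2\sqrt n]$. By \eqref{eq:apriori},
\[
\widetilde F:=f_{j-1}(\eta_j)=F_j\big(1+O(1/\nu_j)\big).
\]
So \eqref{eq:step} applies to step $j-1$ at $\eta_j$. Since $1/\eta_j=F_j/\nu_j$, it gives
\[
F_j=\widetilde F+\frac{f_{j-1}'(\eta_j)}{\widetilde F}+O\big(F_j\sqrt L\,\nu_j^{-3/2}\big).
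\]
On $[\eta_j,\eta_{j-1}]$ we have $|f_{j-1}''|\le6\widetilde F/\eta_j^2$, so Taylor's theorem gives
\[
F_{j-1}=\widetilde F+\frac{f_{j-1}'(\eta_j)}{F_j}+O\big(F_j\nu_j^{-2}\big).
\]
By \eqref{eq:der}, the middle terms of these two expansions differ by $O(F_j\nu_j^{-2})$. Therefore
\begin{equation}\label{eq:ratio}
F_{j-1}/F_j=1+O\big(\sqrt L\,\nu_j^{-3/2}\big).
\end{equation}
For $C_1$ large, it follows that
\[
\nu_{j-1}=(\nu_j+1)\frac{F_{j-1}}{F_j}\ge\nu_j+1-O\big(\sqrt{L/\nu_j}\big)\ge\nu_j+\tfrac12.
\]
Also $\eta_{j-1}^2=\eta_j^2+(\eta_j/F_j)(2+1/\nu_j)\le\eta_j^2+3$, since $F_j\ge\eta_j$. This proves \eqref{eq:path}.

By \eqref{eq:path}, the errors in \eqref{eq:ratio} sum to $O(\sqrt{L/m})$. Hence $F_j=(1+O(\sqrt{L/m}))F_k$ for all $0\le j\le k$. At time zero,
\[
F_0=\eta_0=\eta+\sum_{j=1}^k\frac1{F_j},\qquad\text{so}\qquad F_k=\big(1+O(\sqrt{L/m})\big)\Big(\eta+\frac k{F_k}\Big).
\]
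As a function of $\log x$, the quantity $\log\frac{x}{\eta+k/x}$ has derivative in $[1,2]$, and it vanishes at $x=(\eta+\sqrt{\eta^2+4k})/2$. We conclude that
\begin{equation}\label{eq:cond}
f_k(\eta)=\big(1+O(\sqrt{L/m})\big)\frac{\eta+\sqrt{\eta^2+4k}}2.
\end{equation}
Enlarge $C_1$ so that the relative error here is at most $1/2$. Then $m_k(\eta)\ge C_1L$ implies $m_k(\eta)\ge\eta\sqrt k/2$.

\subsection{Finishing the Proof}

Let $C_*=2C_1$ and $C_*L/\sqrt k\le\eta\le\sqrt n$. Suppose $m_k(\eta)<C_1L$. By continuity there is $\eta'>\eta$ with $m_k(\eta')=C_1L$, and $\eta'\le\sqrt{C_1L}\le\sqrt n$. The preceding argument gives $m_k(\eta')\ge\eta'\sqrt k/2>C_1L$, a contradiction. So \eqref{eq:cond} applies at $\eta$, with $m\ge\eta\sqrt k/2$. \qed

\section{Proof of Lemma~\ref{lem:window}}\label{app:window}

Take $\eta=L^3/\sqrt k$. Since $k\ge L^5$, we have $\eta\le\sqrt k/L^2$. For $k\le j\le k+r\le2k$, Lemma~\ref{lem:local} gives
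\[
f_j(\eta)=\sqrt j\,\big(1+O(1/L)\big),\qquad L^3/2\le m_j(\eta)\le2L^3.
\]
Summing the first formula in \eqref{eq:step}, we obtain
\begin{equation}\label{eq:psisum}
\psi_{k+r}(\eta)-\psi_k(\eta)=\sum_{j=k+1}^{k+r}\log j+O(r/L).
\end{equation}
It remains to compare $\psi_j(\eta)$ with $2\log|\det\bB_j|$ for $j\in\{k,k+r\}$.

We first restore the mean. The difference $\bB_j-\bY_j$ has rank at most one, so the numbers of singular values of the two matrices below any threshold differ by at most one. All these singular values lie in $[0,nK]$. Hence the sums of a monotone function $\phi$ over the two spectra differ by at most $|\phi(nK)-\phi(0)|$. Writing $s_l=s_l(\bB_j)$, we get
\begin{equation}\label{eq:rankone}
\sum_l\log(s_l^2+\eta^2)=\psi_j(\eta)+O(\log n),\qquad \sum_l\frac{\eta^2}{s_l^2+\eta^2}\le2L^3+1.
\end{equation}

Next we bound $\|\bB_j^{-1}\|$. Permute $\bA$ so that $\bB_j$ is its leading block, and partition $\bm G=\bA^{-1}$ accordingly. The block inversion formula gives $\bB_j^{-1}=\bm G_{11}-\bm G_{12}\bS_j\bm G_{21}$, with the second term absent if $j=n$. By \eqref{eq:inv} and $M_j\le n$, it follows that $\|\bB_j^{-1}\|\le2n^{2b+2}$.

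The inequality $\log(1+t)\le t$ rearranges to $\log(1+t)\le\frac t{1+t}\big(1+\log(1+t)\big)$. Applying it with $t=\eta^2/s_l^2$ and using \eqref{eq:rankone},
\[
0\le\sum_l\log\Big(1+\frac{\eta^2}{s_l^2}\Big)\le(2L^3+1)\Big(1+\log\big(1+\eta^2\|\bB_j^{-1}\|^2\big)\Big)\le CL^3\log n.
\]
Thus $2\log|\det\bB_j|=\psi_j(\eta)+O(L^3\log n)$. By \eqref{eq:basic} and \eqref{eq:psisum},
\[
2\sum_{j=k+1}^{k+r}\log u_j=\sum_{j=k+1}^{k+r}\log j+O\big(r/L+L^3\log n\big).
\]
Since $r\ge L^5$ and $\log n\le L$, dividing by $2r$ proves the lemma. \qed

\section{Proof of Lemma~\ref{lem:compare}}\label{app:compare}

Let $\mathcal F_k$ be generated by the first $k$ columns of $\bA$. It determines the first $k$ pivots. Suppose that $k<n$ steps are completed, with pivot rows $p_1,\dots,p_k$. For $i\notin I_k$, define the {\em elimination vector} $\bw_i\in\mathbb R^n$ to equal $1$ at $i$, to equal $-\bA_{i,J_k}\bB_k^{-1}$ on $I_k$, and to vanish elsewhere. It is $\mathcal F_k$-measurable, and
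\[
\bw_i^\top\ba_j=0\quad(j\le k),\qquad \bw_i^\top\ba_j=\bS_k(i,j)\quad(j>k).
\]
Let $\lambda_k=\max_i\|\bw_i\|$, and let $\bw$ be the first $\bw_i$ attaining the maximum. Since $u_{k+1}\ge|\bw^\top\ba_{k+1}|$,
\begin{equation}\label{eq:uQ}
\PP(u_{k+1}\le h\mid\mathcal F_k)\le Q(\bw,h).
\end{equation}

For $j>k+1$, the vector $\ba_j-\ba_{k+1}$ is independent of $\mathcal F_k$ and has independent centered coordinates bounded by $K$. By Hoeffding's inequality, $|\bw_i^\top(\ba_j-\ba_{k+1})|\le K^2\|\bw_i\|$ except with probability $2e^{-K^2/2}$. A union bound shows that, with overwhelming probability, for all $k$,
\begin{equation}\label{eq:Mlambda}
M_k\le u_{k+1}+K^2\lambda_k.
\end{equation}
It remains to compare $u_{k+1}$ with $\lambda_k$.

\subsection{Anti-Concentration at Coarse Scales}

We construct overwhelming events $\mathcal E_k\in\mathcal F_k$ on which
\begin{equation}\label{eq:coarse}
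Q(\bw,\lambda_k/t)\le K^7\big(t^{-1}+(k+1)^{-1/2}\big)\qquad\text{for all }t\ge1.
\end{equation}
For $k<K^7$ the right side exceeds one, and we take $\mathcal E_k$ to be the whole space.

Let $k\ge K^7$ and $k'=\lfloor k/2\rfloor$. Form the $k'\times n$ matrix $\bH$ with rows $(\ba_{2j}-\ba_{2j-1})^\top/\sqrt2$ for $j\le k'$. Its entries are independent, centered, of variance one and bounded by $K$, and $\bH\bw=\bm0$. Let $\mathcal E_k$ be the event that
\[
\big|\|\bH\bv\|-\sqrt{k'}\,\|\bv\|\big|\le K^3\sqrt s\,\|\bv\|
\]
for all $1\le s\le n$ and all $\bv$ with at most $s$ nonzero coordinates. By Lemma~\ref{lem:sv} with $t=\sqrt{sK}$, it fails with probability at most $\sum_{s\ge1}2n^se^{-sK}$, so it is overwhelming.

Write $\bw=\bv+\bv'$, where $\bv$ keeps the $s=\lfloor k/K^7\rfloor\ge1$ coordinates of largest modulus. Then $\bv'$ has at most $k$ nonzero coordinates. On $\mathcal E_k$,
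\[
\tfrac12\sqrt k\,\|\bv\|\le\|\bH\bv\|=\|\bH\bv'\|\le2K^3\sqrt k\,\|\bv'\|.
\]
Hence $\|\bv'\|\ge\lambda_k/(5K^3)$. Also $\|\bv'\|_\infty\le\lambda_k/\sqrt s\le2K^{7/2}\lambda_k/\sqrt{k+1}$. Applying \eqref{eq:BE} to $\bv'$ proves \eqref{eq:coarse}.

\subsection{Anti-Concentration at Fine Scales}

For $j\le k$, let $\bm\ell_j\in\mathbb R^n$ vanish on $I_{j-1}$ and equal $\bS_{j-1}(\cdot,j)/\bS_{j-1}(p_j,j)$ elsewhere. It is a linear combination of $\ba_1,\dots,\ba_j$, so it is orthogonal to $\bw=\bw_i$. Its entry at $p_j$ is one, and partial pivoting ensures $\|\bm\ell_j\|_\infty\le1$. Therefore
\[
|\bw(p_j)|\le|\bw(i)|+\sum_{j<l\le k}|\bw(p_l)|.
\]
So the coordinates of $\bw$, listed in the order $i,p_k,\dots,p_1$, satisfy the hypothesis of Lemma~\ref{lem:nogap}. Since $\|\bw\|_\infty\ge\lambda_k/\sqrt{k+1}$,
\begin{equation}\label{eq:fine}
Q(\bw,h)\le C\big((k+1)^{5/2}h/\lambda_k\big)^c\qquad\text{for all }h\ge1.
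\end{equation}

For thresholds below a constant we use all remaining rows. Given $\mathcal F_k$ and $\bA_{I_k,k+1}$, the entries $\bS_k(i,k+1)$ are the independent variables $A_{i,k+1}$ shifted by constants. By \eqref{eq:bern}, each has modulus below $\kappa/2$ with probability at most $1-\kappa/2$. Thus
\begin{equation}\label{eq:floor}
\PP(u_{k+1}<\kappa/2\mid\mathcal F_k)\le e^{-\kappa n/4}\qquad\text{if }k\le n/2.
\end{equation}

\subsection{Finishing the Proof}

If $k$ steps are completed and $\mathcal E_k$ holds, put
\[
Z_k=\min\big\{\max\{\lambda_k/u_{k+1},1\},\ n^{b+2}\big\},
\]
with $\lambda_k/0=\infty$. Otherwise put $Z_k=1$. Then $Z_k$ is $\mathcal F_{k+1}$-measurable. We claim that, for a constant $c_1>0$,
\begin{equation}\label{eq:Ztail}
\PP(Z_k>t\mid\mathcal F_k)\le K^8t^{-2c_1}\qquad\text{for all }t\ge1.
\end{equation}
We may assume that $t<n^{b+2}$ and that we are in the first case of the definition. Then $Z_k>t$ implies $u_{k+1}<\lambda_k/t$. There are three cases.
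\begin{itemize}
\item Suppose $t\le(k+1)^6$ or $k>n/2$. Then $(k+1)^{-1/2}$ is at most $t^{-1/12}$ or $\sqrt2\,t^{-1/(2b+4)}$, respectively. Apply \eqref{eq:uQ} and \eqref{eq:coarse}.
\item Suppose $t>(k+1)^6$, $k\le n/2$ and $\lambda_k/t\ge\kappa/2$. Apply \eqref{eq:uQ} and \eqref{eq:fine} with $h=2\lambda_k/(\kappa t)\ge1$. The probability is at most $Ct^{-c/2}$.
\item Suppose $k\le n/2$ and $\lambda_k/t<\kappa/2$. By \eqref{eq:floor}, the probability is at most $e^{-\kappa n/4}\le1/t$.
\end{itemize}
This proves \eqref{eq:Ztail}.

Integrating \eqref{eq:Ztail} gives $\EE[Z_k^{c_1}\mid\mathcal F_k]\le1+K^8\le K^9$. By successive conditioning, $\EE\prod_{j=k}^{k+r-1}Z_j^{c_1}\le K^{9r}$. Markov's inequality and a union bound over $(k,r)$ show that, with probability at least $1-n^{-D-1}$, every window satisfies
\begin{equation}\label{eq:Zsum}
\sum_{j=k}^{k+r-1}\log Z_j\le c_1^{-1}\big(9r\log K+(D+3)\log n\big).
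\end{equation}

Finally, intersect this event with \eqref{eq:inv}, \eqref{eq:Mlambda} and all the $\mathcal E_k$. The column $\bS_j(\cdot,j+1)$, extended by zeros, equals $\bA\bz$ for a vector $\bz$ with $z_{j+1}=1$. So \eqref{eq:inv} gives $u_{j+1}\ge n^{-b-1/2}$. Whenever $M_j\le n$, we therefore have
\[
\frac{M_j}{u_{j+1}}\le\min\Big\{1+\frac{K^2\lambda_j}{u_{j+1}},\ n^{b+2}\Big\}\le2K^2Z_j.
\]
Together with \eqref{eq:Zsum}, this proves \eqref{eq:compare}. \qed

\end{document}
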